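\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\mf}{\mathfrak{m}}

\title[The Boltzmann--Grad limit for Riesz potentials]{The Boltzmann--Grad limit for Riesz potentials of infinite range with weak noise}
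\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear, spatially inhomogeneous Boltzmann equation without angular cutoff from $N$ particles that repel each other through the untruncated potential $|x|^{-s}$ and whose velocities are coupled to an arbitrarily weak thermostat. The result holds in every dimension $d\ge2$ and for every $s>d-1$, which is the whole range in which the mean-field force vanishes in the Boltzmann--Grad scaling. The marginals converge in total variation, as $N\to\infty$ and the thermostat is slowly removed, on any time interval on which the Boltzmann equation has a regular solution. Earlier derivations of the nonlinear equation require an interaction of finite range.

The proof compares the systems with $N$ and $N-1$ particles. Using a formula from Hess-Childs, Rosenzweig and Serfaty \cite{HCRS}, we write the potential as an average over length scales and prove a commutator estimate at each scale. Large scales are controlled by the Fisher information. Small scales produce the collision operator, because the recoil of a collision partner cannot be detected in the limit. No expansion in collision trees is used.
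\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Let $d\ge2$ and consider the repulsive Riesz interaction
\begin{equation}
\g(x)=\frac1s|x|^{-s},\qquad K=-\nabla\g,\qquad s>d-1,\qquad \nu:=\frac{d-1}{s}\in(0,1).
\end{equation}
Place $N$ particles on the unit torus $\T^d$, with pair potential $\g(x/\ep)$, in the \emph{Boltzmann--Grad scaling} $N\ep^{d-1}=1$. Kinetic theory predicts that the density $f^t(x,v)$ of a typical particle solves
\begin{equation}\label{eq:B}
\partial_tf+v\cdot\nabla_xf=Q(f,f),
\end{equation}
where, with $u=v-v_*$,
\begin{equation}\label{eq:Q}
Q(p,\psi)(v):=\int_{\R^d}\int_{u^\perp}\big(p(v')\psi(v_*')-p(v)\psi(v_*)\big)\,|u|\,d\rho\,dv_*.
\end{equation}
Here $(v',v_*')$ are the incoming velocities of the orbit of the two-body system
\begin{equation}\label{eq:2body}
\dot y=v-v_*,\qquad \dot v=K(y),\qquad \dot v_*=-K(y)
\end{equation}
that leaves with velocities $(v,v_*)$ and impact parameter $\rho$. In terms of the deflection angle $\theta$, the kernel behaves like $|u|^{1-2\nu}\theta^{-1-\nu}d\theta$ near $\theta=0$. The gain and loss terms are therefore both infinite, and one speaks of the equation \emph{without cutoff}. The mean-field force has size $N\ep^s=\ep^{s-d+1}$, so it disappears exactly when $s>d-1$. For $d=3$, this range contains Maxwell molecules ($s=4$), all hard potentials ($s>4$), and the soft potentials with $2<s<4$.

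Deriving \eqref{eq:B} from particles with such forces is a long-standing problem. Lanford \cite{Lan} treated hard spheres for short times. His theorem was extended to compactly supported potentials by King \cite{King}, Gallagher--Saint-Raymond--Texier \cite{GST}, and Pulvirenti--Saffirio--Simonella \cite{PSS}. Deng, Hani and Ma \cite{DHM} removed the restriction to short times for hard spheres. These proofs expand in collision histories and need a finite total cross section.

Without cutoff, the derivations known to us lead to linear equations. Desvillettes and Pulvirenti \cite{DP} considered a Lorentz gas with a truncated power law. Ayi \cite{Ayi} considered a tagged particle near equilibrium for very rapidly decaying potentials, and Egginton and Theil \cite{ET} a Rayleigh gas. Le Bihan \cite{LB} obtained the linearized equation from potentials of slowly diverging range.

A classical way to approach such problems is to keep the Hamiltonian forces and add a weak noise that leaves no trace in the limit equation, as Olla, Varadhan and Yau \cite{OVY} did for the Euler equations. We solve the problem in this form. Our noise acts on each velocity separately and carries no information about collisions. This differs from Kac-type models and from the stochastic hard spheres of Rezakhanlou \cite{Rez}, in which the collisions themselves are random.

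\subsection{New derivation theorem}
Let $K_\ep(x):=\ep^s\sum_{m\in\Z^d}K(x+m)$, an absolutely convergent sum. Let $M$ be the standard Gaussian density on $\R^d$ and let $\sigma\in(0,1]$. The system with $n$ particles is
\begin{equation}\label{eq:sde}
dx_i=v_i\,dt,\qquad dv_i=\sum_{j\ne i}K_\ep(x_i-x_j)\,dt+\sqrt{2\sigma}\,dW_i,\qquad 1\le i\le n.
\end{equation}
In addition, each particle carries a Poisson clock of rate $\sigma$, and its velocity is redrawn from $M$ when the clock rings, as in Andersen's thermostat \cite{And}. All sources of noise are independent. As in Lanford's theorem, the initial law is
\begin{equation}\label{eq:init}
F_n^0:=\mathcal Z_n^{-1}(f^0)^{\otimes n}\prod_{i<j}\indic_{|x_i-x_j|>\ep}.
\end{equation}
We write $F_n^t$ for the law at time $t$ and $F^t_{n;k}$ for its $k$-particle marginal.

We call a probability density $f\in C^1([0,T]\times\T^d\times\R^d)$ a \emph{regular solution} if it solves \eqref{eq:B}, is $C^2$ in $(x,v)$, and satisfies, for some $A\ge1$,
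\begin{equation}\label{eq:reg}
|\partial_{x,v}^\alpha f^t(x,v)|\le Ae^{-|v|^2/A},\qquad |\alpha|\le2.
\end{equation}
Such a solution conserves $\int|v|^2f^t$.

\begin{thm}\label{thm:main}
Let $d\ge2$, $s>d-1$ and $N\ep^{d-1}=1$. Let $f$ be a regular solution on $[0,T]$. There is a constant $C=C(d,s,A,T)$ such that for every $\sigma\in(0,1]$ and $k\ge1$,
\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\ \sup_{t\in[0,T]}\big\|F_{N;k}^t-(f^t)^{\otimes k}\big\|_{L^1}\le Ck\,\sigma\exp\big(C|\log\sigma|^{1-\nu}\big).
\end{equation}
\end{thm}

The right-hand side is $k\sigma^{1-o(1)}$ as $\sigma\to0$. An error of order $\sigma$ is expected, since \eqref{eq:B} does not contain the thermostat. We make no smallness assumption on $T$ or $f$, and $f$ may vanish on open sets.

\begin{remark}
The noise is essential to the proof, and Theorem \ref{thm:main} says nothing about the purely Hamiltonian system $\sigma=0$. To our knowledge, it is the first derivation of the nonlinear equation \eqref{eq:B} from inverse power forces, with or without noise, even for short times.
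\end{remark}

\subsection{Proof method}
The difficulty is the following. Cutting the potential at distance $R\ep$ leaves a cross section $R^{d-1}$, and hence stability constants that are exponential in $R^{d-1}$. The discarded tail is only polynomially small in $R$. We need an argument in which $R$ never enters a Gr\"onwall constant.

We estimate $\|F_{n+1}-f\otimes F_n\|_{L^1}$ by testing against a bounded solution $\Phi$ of the backward equation for $n+1$ particles. The source term is a commutator: it measures the failure of the insertion of a particle to commute with the dynamics. The inserted particle is independent of the others, so its position can be integrated out.

The first ingredient is a splitting of the potential into near and far parts, which we write using a formula from the work of Hess-Childs, Rosenzweig and Serfaty \cite{HCRS} on modulated energies. They leave the particles as point masses and truncate the potential by means of the wavelet-type representation
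\begin{equation}\label{eq:rep}
\g(x)=\int_0^\infty\la^{-s}\phi(x/\la)\frac{d\la}{\la},\qquad \g_\eta(x):=\int_\eta^\infty\la^{-s}\phi(x/\la)\frac{d\la}\la.
\end{equation}
A commutator estimate for $\g_\eta$ is obtained by averaging estimates at the individual scales $\la$, and the short-range remainder $\g-\g_\eta$ is treated separately. Our commutator bound has a similar form. Where they use a Kato--Ponce inequality, our estimate at scale $\la$ uses the Fisher information in velocity and has size $\la^{d-1-s}$. It is integrable at infinity exactly when $s>d-1$. We do not need positive definiteness, so we can take $\phi$ compactly supported. The remainder $\g-\g_R$ then has finite range.

In \cite{HCRS} the remainder is an error term, whereas here it produces the collision operator. The second ingredient, Proposition \ref{prop:key}, is the main new step. It states that, during a collision, $\Phi$ depends on the outgoing velocity of the inserted particle but not on that of its partner. The proof uses only energy and entropy bounds, and does not assume that the gas is close to $f$. Its error therefore vanishes as $N\to\infty$ for each fixed $R$. Once the recoil has been removed, the grazing singularity acts only on the regular function $f$, and the Gr\"onwall constant is independent of $R$.

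Several other tools are borrowed. Bounded backward solutions were brought to mean-field limits by Bresch, Duerinckx and Jabin \cite{BDJ}. Fisher information bounds per particle are used as in \cite{GPV,FHM}, and the removal of a few particles by Girsanov's theorem appears in \cite{JTT}. Lemma \ref{lem:scat} is a version of Bogoliubov's computation of the collision integral \cite{Bog}. Lemma \ref{lem:q} is close to an estimate of Desvillettes and Mouhot \cite{DM}. The sequential coupling in Section \ref{sec:app} is Marton's \cite{Mar}. For recent results on singular forces in the mean-field scaling, where no collision operator survives, see \cite{BJS,FW,JW,NN}.

\subsection{Applications}
The thermostat can be removed along with the limit $N\to\infty$.

\begin{cor}\label{cor:van}
Under the assumptions of Theorem \ref{thm:main}, there is a sequence $\sigma_N\to0$ such that the system with noise $\sigma_N$ satisfies, for every $k$,
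\[
\sup_{t\in[0,T]}\|F^t_{N;k}-(f^t)^{\otimes k}\|_{L^1}\longrightarrow0.
\]
If $f$ is regular on every bounded time interval, then $T$ may be replaced by a sequence $T_N\to\infty$.
\end{cor}

Regular solutions exist for $d=3$ and every $s>2$. For smooth data whose derivatives have Gaussian decay, they exist for a positive time by \cite{AMUXY}. For small smooth perturbations of a Maxwellian they are global, by \cite{GS}. These existence results are not used in our proofs.

\subsection{Remaining questions}
The main question is the case $\sigma=0$. Our argument is qualitative in $N$, so a first step would be to allow $\sigma_N$ to be a negative power of $N$. A second question is whether the Poisson clocks can be dropped. We use them to ensure that a collision cannot send a particle to a velocity that is otherwise almost forbidden. Finally, at $s=d-1$ one expects both a collision operator and a Vlasov term. Our average over scales diverges logarithmically in that case.

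\subsection{Organization of article}
Section \ref{sec:pot} treats the truncation, the two-body problem and the a priori bounds. Section \ref{sec:comm} contains the commutator estimate. Section \ref{sec:coll} describes the backward solution during a collision. Section \ref{sec:app} proves Theorem \ref{thm:main} and Corollary \ref{cor:van}.

\subsection{Notation}
We write $z=(x,v)$, $\jp v=(1+|v|^2)^{1/2}$ and $\langle\Phi,G\rangle=\int\Phi G$. Differences of points of $\T^d$ are represented in $[-\frac12,\frac12)^d$. Throughout, $\ep=N^{-1/(d-1)}$ and $n=N-m$ for a fixed integer $m$. Limits are taken as $N\to\infty$ with $\sigma$ fixed, and $a\ll b$ means $a/b\to0$. Constants $C$ depend only on $d,s,A,T$, except that in Section \ref{sec:coll} they may also depend on $\sigma$. Other dependences are shown by subscripts.

\section{The Riesz interaction}\label{sec:pot}

\subsection{Truncation of the potential}
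Fix a radial $\phi\in C_c^\infty(B(0,1))$ with $\phi\ge0$ and $s\int_0^\infty r^{s-1}\phi(r)\,dr=1$. The substitution $r=|x|/\la$ gives \eqref{eq:rep}; compare \cite[Section 2.1]{HCRS}.

\begin{lemma}\label{lem:trunc}
For $\eta>0$, the function $\g_\eta$ is smooth, $0\le\g_\eta\le\g$, and $\g_\eta=\g$ outside $B(0,\eta)$. Moreover,
\[
|\nabla\g_\eta(x)|\le C(\eta+|x|)^{-s-1},\qquad \|\nabla\g_\eta\|_{L^1(\R^d)}\le C\eta^{d-1-s}.
\]
\end{lemma}

\begin{proof}
The integrand at scale $\la$ is smooth, nonnegative and supported in $B(0,\la)$. Its derivatives of order $j$ are bounded by $C_j\la^{-s-j}$. Integrate over $\la\ge\max(\eta,|x|)$, and use $s+1>d$ for the last bound.
\end{proof}

\subsection{Two-body scattering}
Along an orbit of \eqref{eq:2body}, the energy $\frac14|u|^2+\g(y)>0$ is conserved and $\frac{d^2}{d\tau^2}\frac{|y|^2}2=|u|^2+2|y|^{-s}$. Hence
\begin{equation}\label{eq:escape}
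|y(\tau)|\ge c\jp\tau
\end{equation}
for some $c>0$ depending on the orbit. The velocities thus have limits $v^+,v_*^+$, approached at rate $O(\tau^{-s})$, and $u^+:=v^+-v_*^+\ne0$. Since $s>1$, the limit $y^+:=\lim_{\tau\to\infty}(y(\tau)-\tau u^+)$ exists too.

We use the following classical fact of short-range scattering theory \cite{Sim}, \cite[Chapter 2]{DG}: \emph{the map $(y,v,v_*)\mapsto(y^+,v^+,v_*^+)$ is a bijection of $\R^{3d}$ up to null sets, preserves Lebesgue measure, and conjugates \eqref{eq:2body} to free motion.} The singularity of $\g$ plays no role here, since orbits of bounded energy stay away from it.

Fix a smooth $\chi:\R^d\to[0,1]$ with $\chi=0$ on $B(0,1)$ and $\chi=1$ outside $B(0,2)$. Let
\[
\Tc:=(v-v_*)\cdot\nabla_y+K(y)\cdot(\nabla_v-\nabla_{v_*}).
\]
In the next two lemmas, $p$ and $\psi$ are $C^1$, the functions $p$ and $\nabla p$ have Gaussian decay, and $\jp v\psi,\nabla\psi\in L^1$.

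\begin{lemma}\label{lem:scat}
The integral \eqref{eq:Q} converges absolutely in $L^1(dv)$. For bounded measurable $\varphi$,
\[
\int_{\R^{3d}}\varphi(v^+)\,\Tc\big(\chi(y)p(v)\psi(v_*)\big)\,dy\,dv\,dv_*=-\int_{\R^d}\varphi\,Q(p,\psi).
\]
\end{lemma}

\begin{proof}
The function $\Tc(\chi p\psi)$ is integrable because $\chi K\in L^1$. Use the coordinates $(y^+,v^+,v_*^+)$ and write $y^+=\rho+\tau u^+$ with $\rho\perp u^+$. Then $dy^+=|u^+|\,d\rho\,d\tau$ and $\Tc=\partial_\tau$. The integral of $\Tc(\chi p\psi)$ in $\tau$ is the outgoing value of $p\otimes\psi$ minus its incoming value. Both assertions follow from Fubini's theorem.
\end{proof}

The next lemma shows that $Q(p,\psi)$ can be bounded with no derivative of $\psi$.

\begin{lemma}\label{lem:q}
We have $Q(p,\psi)=\int q[p](\cdot,v_*)\psi(v_*)\,dv_*$, where $q$ is linear in $p$, commutes with simultaneous translations of $v$ and $v_*$, and satisfies
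\begin{equation}\label{eq:q}
\|q[p](\cdot,v_*)\|_{L^1}\le C\int_{\R^d}|u|^{1-2\nu}\big(|p(v)|+|u||\nabla p(v)|\big)\,dv.
\end{equation}
In particular, for a regular solution $f$, the map $(t,x,v_*)\mapsto q^t(x,\cdot,v_*):=q[f^t(x,\cdot)](\cdot,v_*)$ is continuous into $L^1(\R^d)$, with norm at most $C\jp{v_*}^{2-2\nu}$.
\end{lemma}

\begin{proof}
By scaling, $\theta$ is a function of $|\rho||u|^{2/s}$. Let $\beta(d\theta)$ be the image of $d\rho$ when $|u|=1$. In that case, conservation of angular momentum gives $|y|\ge|\rho|$ and $\int|K(y)|\,d\tau\le\pi|\rho|^{-s}$. Thus $\theta\le C\min(1,|\rho|^{-s})$, and $\int\theta\,\beta(d\theta)<\infty$ because $s>d-1$.

Restrict \eqref{eq:Q} to $\theta\ge\theta_0$ and exchange pre- and post-collisional variables. Translate so that the incoming velocity of the partner is $v_*=0$. A particle with velocity $v$ then jumps, at rate $|v|^{1-2\nu}\beta(d\theta)$, to a uniformly chosen vector of length $|v|\cos(\theta/2)$ at angle $\theta/2$ from $v$. Let $\mathsf M_\alpha$ denote the average over vectors of the same length at angle $\alpha$, which is self-adjoint, and let $\mathsf D_cP:=c^{-d}P(\cdot/c)$. The truncated kernel is
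\[
\int_{\theta\ge\theta_0}\big(\mathsf D_{\cos(\theta/2)}\mathsf M_{\theta/2}P-P\big)\,\beta(d\theta),\qquad P:=|v|^{1-2\nu}p.
\]
Both operators are contractions of $L^1$. Integrating along great circles and along rays gives
\[
\|\mathsf M_\alpha P-P\|_{L^1}\le\alpha\big\||v|\nabla P\big\|_{L^1},\qquad \|\mathsf D_cP-P\|_{L^1}\le|\log c|\,\|\operatorname{div}(vP)\|_{L^1}.
\]
Use these bounds for $\theta\le\pi/2$ and the contraction property otherwise. The integrand then has norm at most $C\theta$ times the integral in \eqref{eq:q}. Let $\theta_0\to0$. The last assertion follows from \eqref{eq:q}, \eqref{eq:reg} and dominated convergence, since $1-2\nu>-1$.
\end{proof}

\subsection{Energy and entropy control}\label{ssec:apriori}
We have $K_\ep=-\nabla V_\ep$ for an even periodic potential with $0\le V_\ep(x)-\g(x/\ep)\le C\ep^s$ on the unit cell. Set $H_n:=\frac12\sum_i|v_i|^2+\sum_{i<j}V_\ep(x_i-x_j)$.

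Integrating out one particle gives $1-C\ep\le\mathcal Z_{j+1}/\mathcal Z_j\le1$ for $j\le2N$. It follows that $F_n^0\le C^n$, that the first two marginals are at most $(1+C\ep)f^0$ and $(1+C\ep)(f^0)^{\otimes2}\indic_{|x_1-x_2|>\ep}$, and that
\begin{equation}\label{eq:time0}
\|F^0_{n+1}-f^0\otimes F_n^0\|_{L^1}\le C\ep,\qquad \frac1n\E H_n(0)\le\frac12\int|v|^2f^0+o(1).
\end{equation}
For the second bound we used $n\ep^s\int_{\ep<|x|<1}|x|^{-s}dx\to0$.

By It\^o's formula, $H_n(t)-\frac{3d}2n\sigma t$ is a local supermartingale. Hence \eqref{eq:sde} is globally well posed. Also, the probability that two particles come within distance $\ep N^{-2/s}$ before time $T$ is $O(1/N)$, since this requires $H_n\ge N^2/s$.

By Lemma \ref{lem:trunc}, replacing $\g$ with $\g_{N^{-2/s}}$ therefore changes $F_n^t$ by $o(1)$ in $L^1$, uniformly in $t\le T$, and does not increase the initial energy. At the same cost, we may replace $F_n^0$ by a symmetric $C_c^\infty$ density bounded by $C^n$ for which \eqref{eq:time0} still holds. \emph{We make both replacements from now on and keep the same notation.} Then $K_\ep$ is smooth, $|K_\ep(x)|\le C\ep^s|x|^{-s-1}$, and $F_n^t$ is smooth and rapidly decaying.

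Abbreviate $F=F_n$. Write $F^t=\bar F^t\,\psi(v_1)$, where $\bar F^t:=\int F^tdv_1$ and $\psi$ is the conditional density of $v_1$ given all other variables. Define
\[
I(t):=\int\bar F^t\int\frac{|\nabla\psi|^2}{\psi}\,dv_1,\qquad J(t):=\int\bar F^t\int(\psi-M)\log\frac\psi M\,dv_1.
\]

\begin{lemma}\label{lem:apriori}
The following hold, uniformly in $t\le T$ where applicable.
\begin{enumerate}
\item $\int|v_1|^2F^t\le\int|v|^2f^t+C\sigma+o(1)$.
\item $\int_0^T(I+J)\,dt\le C/\sigma$.
\item If $\ell\ll N^{-1/d}$, then $F^t(\min_{j\ne1}|x_1-x_j|\le\ell)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the supermartingale property, \eqref{eq:time0} and $V_\ep\ge0$. The Hamiltonian vector field is divergence free, so the entropy inequality reads
\[
\int F^t\log F^t+\sigma n\int_0^t(I+J)\le\int F^0\log F^0+\frac{\sigma n}2\int_0^t\!\!\int|v_1|^2F\le Cn.
\]
(To justify it, test the equation with $\log(F+\alpha)$ and let $\alpha\to0$.) By (1), $\int F^t\log F^t\ge-Cn$. This gives (2). It also shows that the law of the positions has entropy at most $Cn$ relative to the uniform law.

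Let $\mathcal N$ be the number of particles with a neighbor within distance $\ell$. Insert independent uniform points one at a time. Each insertion increases $\mathcal N$ with conditional probability at most $Cn\ell^d$. The increase is at most $C$, because the isolated points are $\ell$-separated. Hence $\E e^{L\mathcal N}\le\exp(Cn^2\ell^de^{CL})$ under the uniform law. The variational formula for the entropy gives
\[
\frac1n\int\mathcal NF^t\le\frac{C+Cn\ell^de^{CL}}L.
\]
Let $N\to\infty$ and then $L\to\infty$ to obtain (3).
\end{proof}

For sequences of finite measures, write $\pi\preceq\pi'$ if $\lim_{L\to\infty}\limsup_N\|(\pi-L\pi')_+\|=0$. This relation is transitive and is preserved by Markov kernels. It is unaffected by $o(1)$ changes in total variation. If $\pi\preceq\pi'$, then convergence in $\pi'$-measure implies convergence in $\pi$-measure.

For $L\ge2$, the integrand of $J$ is at least $\frac12\psi\log L$ where $\psi>LM$, and at least $\frac12M\log L$ where $M>L\psi$. Part (2) therefore gives, on $[0,T]$,
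\begin{equation}\label{eq:contig}
dt\,F^t\ \preceq\ dt\,M(v_1)\bar F^t\ \preceq\ dt\,F^t.
\end{equation}

\section{Commutator estimates}\label{sec:comm}

We add a particle $z_0$ to the configuration $Z=(z_1,\dots,z_n)$. Let $\mathcal L$ be the generator for these $n+1$ particles. The noise contributes $\sigma\mathcal A$ in each velocity, where $\mathcal A\varphi=\Delta\varphi+\int\varphi M-\varphi$. Put
\[
\chi_j:=\chi\Big(\frac{x_0-x_j}\ep\Big),\qquad \Xc:=\prod_{j=1}^n\chi_j.
\]
For a function $p^t(z_0)$, the equation for $F$ gives
\begin{equation}\label{eq:res}
\mathcal R[p]:=(\partial_t-\mathcal L^*)(\Xc\,p\otimes F)=\Xc\,(\partial_tp+v\cdot\nabla_xp-\sigma\mathcal A^*p)\otimes F+\Cc[p],
\end{equation}
with the commutator
\begin{equation}\label{eq:comm}
\Cc[p]:=\sum_{j=1}^n\Big(\prod_{k\ne j}\chi_k\Big)\Big[(v_0-v_j)\cdot(\nabla_{x_0}\chi_j)+\chi_jK_\ep(x_0-x_j)\cdot(\nabla_{v_0}-\nabla_{v_j})\Big](p\otimes F).
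\end{equation}
For $R\ge2$, let $\Cc_R[p]$ be the same expression with the force of $\g-\g_R$ in place of that of $\g$. Set $|p|_*:=\sup_x\int(\jp v|p|+|\nabla_vp|)\,dv$. The cutoff removes little mass:
\begin{equation}\label{eq:cut}
\|(1-\Xc)\,p\otimes F\|_{L^1}\le C\ep\sup_x\int|p|\,dv.
\end{equation}

\begin{prop}\label{prop:comm}
At each time $t\le T$,
\[
\|\Cc[p]\|_{L^1}\le C|p|_*\big(1+\sqrt{I}\big),\qquad \|\Cc[p]-\Cc_R[p]\|_{L^1}\le C|p|_*R^{d-1-s}\big(1+\sqrt{I}\big).
\]
\end{prop}

\begin{proof}
We integrate first in $z_0$. Since $\|\nabla_{x_0}\chi_j\|_{L^1(dx_0)}\le C\ep^{d-1}$, the first terms of \eqref{eq:comm} contribute at most $Cn\ep^{d-1}|p|_*\int\jp{v_1}F\le C|p|_*$.

The part of the force at scale $\la$ in \eqref{eq:rep} is
\[
K^\la_\ep(x)=-\frac{\la^{-s-1}}{\ep}\sum_{m\in\Z^d}\nabla\phi\Big(\frac{x+m}{\ep\la}\Big),\qquad \|K_\ep^\la\|_{L^1(\T^d)}\le C\ep^{d-1}\la^{d-1-s}.
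\]
By Cauchy--Schwarz, $\|\nabla_{v_j}F\|_{L^1}\le\sqrt I$. Therefore
\[
\sum_{j=1}^n\big\|K_\ep^\la(x_0-x_j)\cdot(\nabla_{v_0}-\nabla_{v_j})(p\otimes F)\big\|_{L^1}\le C|p|_*\la^{d-1-s}\big(1+\sqrt I\big).
\]
Only scales $\la\ge1$ contribute on the support of $\chi_j$. Integrate against $d\la/\la$ over $\la\ge1$ for the first estimate, and over $\la\ge R$ for the second.
\end{proof}

For each $N$, choose $t_*\le T$ and a function $\Phi^{t_*}\in C_c^\infty$ that is symmetric in $z_1,\dots,z_n$ and satisfies $|\Phi^{t_*}|\le1$. Let $\Phi^t:=e^{(t_*-t)\mathcal L}\Phi^{t_*}$. This function is smooth, has the same symmetry, and is bounded by $1$. The choices for different $N$ are arbitrary, so the limits below are uniform in them. For $t_1\le t_2\le t_*$,
\begin{equation}\label{eq:dual}
\Big[\langle\Phi^t,\Xc\,p^t\otimes F^t\rangle\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\langle\Phi^t,\mathcal R[p]\rangle\,dt.
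\end{equation}

As a first consequence, a single velocity $v_1$ has little influence on $\Phi$. Let $Z^{a}$ be the configuration $Z$ with $v_1$ replaced by $a$, and set
\[
D(t,Z):=\iint\Xc\,\big|\Phi^t(z_0,Z^a)-\Phi^t(z_0,Z)\big|^2e^{-|v_0|^2/4}M(a)\,da\,dz_0.
\]

\begin{cor}\label{cor:dir}
We have $\int_0^{t_*}\!\int D\,F^t\,dZ\,dt\le C_\sigma/n$.
\end{cor}

\begin{proof}
The function $(\partial_t+\mathcal L)\Phi^2$ is the carr\'e du champ of the noise. It is at least $\sigma\sum_{j\ge1}\int(\Phi|_{v_j=a}-\Phi)^2M(a)\,da$. Pair it with $\Xc\,p\otimes F$ for $p=e^{-|v|^2/4}$, and use symmetry:
\[
\sigma n\int_0^{t_*}\!\!\int D\,F^t\le\|p\|_{L^1}+\int_0^T\|\mathcal R[p]\|_{L^1}\,dt.
\]
The right-hand side is at most $C_\sigma$ by Proposition \ref{prop:comm} and Lemma \ref{lem:apriori}(2).
\end{proof}

\section{The backward solution during a collision}\label{sec:coll}

\subsection{Statement}
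We need a time scale $h\to0$ and two lengths $b,\ell$ such that
\begin{equation}\label{eq:scales}
\ep^{2s}\ll b^{2s+1},\qquad \ep\ll b\ll\ell\ll N^{-1/d}\ll h^{3/2},\qquad hb^{d-1}\ll\ell^d.
\end{equation}
Since $2s+1>2d-1\ge3d/2$, we can choose $c_0$ with $\frac1{2s+1}<c_0<\frac2{3d}$. Then
\[
h=N^{-c_0},\qquad b=N^\gamma\ep^{2s/(2s+1)},\qquad \ell=N^{-1/d-\gamma}
\]
satisfy \eqref{eq:scales} for small $\gamma>0$. The Brownian noise hides encounters at distances larger than $b$. During the time $h$, a particle typically has no closer encounter, and its position is randomized on a scale larger than $N^{-1/d}$.

A \emph{free particle} solves $dx=v\,dr$, $dv=\sqrt{2\sigma}\,dW$ and has no Poisson clock. For $t\le t_*-2h$, define
\begin{equation}
\Psi^t(z_0,Z):=\E\,\Phi^{t+2h}\big(z_0(2h),Z(2h)\big),
\end{equation}
where particle $0$ is free and $Z$ evolves independently as the $n$-particle system. Given its final velocity, the final position of particle $0$ is Gaussian with variance comparable to $h^3$. Hence
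\begin{equation}\label{eq:Lip}
|\Psi^t|\le1,\qquad|\nabla_{x_0}\Psi^t|\le Ch^{-3/2}.
\end{equation}

Write $Z'=(z_2,\dots,z_n)$ and $\omega=(t,x_1,Z')$. Give $\omega$ the measure $\mf:=dt\,\bar F^t$ on $0\le t\le t_*-2h$. The \emph{parameters} $y,v,v_*,a,a',a''\in\R^d$ are independent with law $M$. In this section, ``probability'' refers to the measure of mass at most $T$ formed from $\mf$, the parameters and the noises. We write $U\simeq U'$ if $U-U'\to0$ in probability. Two rules are used repeatedly.
\begin{enumerate}
\item[(P1)] The relation $\simeq$ is preserved when the parameters are composed with a fixed map for which preimages of null sets are null. The map $(y,v,v_*)\mapsto(v^+,v_*^+)$ is of this kind.
\item[(P2)] By \eqref{eq:contig}, one parameter may be replaced by the true velocity $v_1$, so that $(t,Z)$ has distribution $dt\,F^t$.
\end{enumerate}

\begin{prop}\label{prop:key}
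There is a function $\bar X(\omega,v)$ with $|\bar X|\le1$ such that
\begin{align}
\Phi^t\big((x_1+\ep y,v),(x_1,v_*),Z'\big)&\simeq\bar X(\omega,v^+),\label{eq:K1}\\
\Psi^t\big((x_1,v),(x_1,v_*),Z'\big)&\simeq\bar X(\omega,v).\label{eq:K2}
\end{align}
\end{prop}

The proof occupies the rest of the section. We use Girsanov's theorem in the following form.

\begin{lemma}\label{lem:gir}
Let $\Pb,\mathbb Q$ be the path laws of two systems with the same initial data and noise, whose velocity drifts differ by a bounded adapted vector $B$. For every stopping time $\tau\le2h$, every event $E$ determined by time $\tau$, and every $\alpha>0$,
\[
|\Pb(E)-\mathbb Q(E)|\le\mathbb Q\Big(\int_0^\tau|B|^2dr\ge\alpha\Big)+\sqrt{\alpha/\sigma}.
\]
\end{lemma}

\begin{proof}
Stop when $\int|B|^2$ reaches $\alpha$. The stopped laws have relative entropy at most $\alpha/(4\sigma)$. Apply Pinsker's inequality to the parts of $E$ and $E^c$ on which this stop does not occur before $\tau$.
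\end{proof}

We call $\int|B|^2dr$ the \emph{cost} of the drift. Forces whose cost tends to zero in probability can thus be switched on with a change $o(1)$ in total variation. Conditionally on $\omega$ and the parameters, this change is $\simeq0$. The same is true of switching on one or two Poisson clocks for a time $2h$, which we do without further mention.

\subsection{Decoupling from the environment}
The \emph{environment} $(x_k(r),v_k(r))_{k\ge2}$, $0\le r\le2h$, is the system of $n-1$ particles started from $Z'$. A \emph{straight probe} is a free particle started from $(x_1,a)$, with independent noise. A \emph{broken probe} is the same, except that its velocity is reset to $a'$ at time $h$. Set
\[
\kappa_r(x):=\Big(\frac b{b+r}\Big)^d\Big(1+\frac{|x|}{b+r}\Big)^{-s-1},\qquad\text{so that}\quad\int_{\T^d}\kappa_r\le Cb^d.
\]
For a path $\xi$ in $\T^d$, define
\[
\Hc(\xi,\tau):=\sum_{k\ge2}\kappa_0(\xi(0)-x_k(0))+\frac1b\int_0^\tau\sum_{k\ge2}\jp{v_k(r)}\,\kappa_0(\xi(r)-x_k(r))\,dr.
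\]

Suppose that $|\dot\xi|\le L$. Since $|\nabla\kappa_0|\le C\kappa_0/b$, the function $S(r):=\sum_k\kappa_0(\xi(r)-x_k(r))$ satisfies $\sup_{r\le\tau}S\le C_L\Hc(\xi,\tau)$. If this bound is less than $2^{-s-1}$, then every $x_k$ stays at distance more than $b$ from $\xi$. At such distances, $|K_\ep|\le C\ep^sb^{-s-1}\kappa_0\le Cb^{-1/2}\kappa_0$ by \eqref{eq:scales}. Therefore, in that case,
\begin{equation}\label{eq:cost}
\int_0^\tau\Big(\sum_{k\ge2}|K_\ep(\xi-x_k)|\Big)^2dr\le\frac Cb\int_0^\tau S^2\,dr\le C_L\Hc(\xi,\tau)^2.
\end{equation}
The left-hand side controls the cost of all forces between $\xi$ and the environment, in both directions.

\begin{lemma}\label{lem:probe}
If $\xi$ is the position of a straight or broken probe, then $\Hc(\xi,2h)\simeq0$.
\end{lemma}

\begin{proof}
Consider the following functional, which does not involve the probe:
\[
\Lambda(\tau):=\sum_{k\ge2}\kappa_0(x_1-x_k(0))+\frac1b\int_0^\tau\sum_{k\ge2}\jp{v_k(r)}\,\kappa_r(x_1-x_k(r))\,dr.
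\]
Here and below, $x_j$ without an argument is the initial position.

\emph{Step 1: the full system.} We first evaluate $\Lambda$ along the full $n$-particle system started from $F^t$, which is exchangeable. Let $r_0:=\sqrt{b\ell}$. Let $\mathcal I$ be the set of $j$ for which $x_j$ has no neighbor within distance $\ell$. Let $\mathcal I'\subset\mathcal I$ consist of those $j$ for which no other particle enters $B(x_j,\ell/4)$ before time $r_0$.

The balls $B(x_j,\ell/2)$, $j\in\mathcal I$, are disjoint. An entering particle travels at least $\ell/4$ inside the corresponding ball. Hence
\[
|\mathcal I\setminus\mathcal I'|\le\frac4\ell\sum_k\int_0^{r_0}|v_k(r)|\,dr.
\]
By Lemma \ref{lem:apriori}(1) and (3), $\Pb(1\notin\mathcal I')\le o(1)+Cr_0/\ell\to0$.

For any point $x$, comparison with integrals over the disjoint balls $B(x_j,\ell/8)$ gives
\[
\sum_{j\in\mathcal I,\ |x-x_j|\ge\ell/4}\kappa_r(x_j-x)\le C(b/\ell)^d.
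\]
At most one $j\in\mathcal I$ has $|x-x_j|<\ell/4$. If $x=x_k(r)$ and $j\in\mathcal I'\setminus\{k\}$, this can only occur for $r\ge r_0$, and that term is at most $(b/r)^d$. Averaging over the label $1$ and using Lemma \ref{lem:apriori}(1), we obtain
\[
\E\big[\indic_{1\in\mathcal I'}\Lambda(2h)\big]\le C\Big((b/\ell)^d+hb^{d-1}\ell^{-d}+(b/r_0)^{d-1}\Big)\to0,
\]
uniformly in $t$. Choose $\alpha_N\to0$ such that $\Pb(\Lambda(2h)\ge\alpha_N)\to0$ in the full system. Let $\tau$ be the first time at which $\Lambda\ge\alpha_N$, or $2h$ if there is none.

\emph{Step 2: the stopped probe.} Now evaluate $\Lambda$ and $\tau$ along the environment. The value $\Lambda(0)$ has the same law as in Step 1, so $\Lambda(\tau)\le\max(\Lambda(0),\alpha_N)\simeq0$.

Let $E_L$ be the event that the probe has speed at most $L$ on $[0,2h]$. On $E_L$, the point $\xi(r)$ lies in $B(x_1,Lr)$. It depends on $a$ through the term $\min(r,h)a$, so its density on $E_L$ is at most $Cr^{-d}$. It follows that
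\[
\E\big[\indic_{E_L}\kappa_0(\xi(r)-x)\,\big|\,\omega\big]\le C_L\kappa_r(x_1-x).
\]
Indeed, if $r\le b$ or $|x-x_1|\ge2Lr$, this holds pointwise because $s+1>d$. Otherwise, use the density bound and $\int\kappa_0\le Cb^d$.

Given $\omega$, the probe is independent of the environment. The conditional expectation of $\indic_{E_L}\Hc(\xi,\tau)$ given $\omega$ and the environment is thus at most $C_L\Lambda(\tau)$. Letting $L\to\infty$ after $N\to\infty$, we get $\Hc(\xi,\tau)\simeq0$.

\emph{Step 3: removing the stopping time.} By (P2), Step 2 applies to the straight probe with $a=v_1$. By \eqref{eq:cost} and Lemma \ref{lem:gir}, the joint law of this probe and the environment up to time $\tau$ is $o(1)$-close to that of the full system. By Step 1, the event $\{\Lambda(\tau)\ge\alpha_N\}$ therefore has vanishing probability for the environment too. Outside this event $\tau=2h$, and Step 2 gives the lemma.
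\end{proof}

\subsection{The binary collision}
Let particles $0$ and $1$ be free, started from $(x_1,v)$ and $(x_1,a)$, with noises independent of each other and of the environment. Define
\[
X(\omega,v,a):=\E\,\Phi^{t+2h}\big(z_0(2h),z_1(2h),Z'(2h)\big),
\]
where the expectation is over the noises. By Lemma \ref{lem:probe}, we may switch on the forces between particle $1$ and the environment. This gives
\begin{equation}\label{eq:PsiX}
\Psi^t\big((x_1,v),(x_1,v_*),Z'\big)\simeq X(\omega,v,v_*).
\end{equation}

\begin{lemma}\label{lem:binary}
We have $\Phi^t\big((x_1+\ep y,v),(x_1,v_*),Z'\big)\simeq X(\omega,v^+,v_*^+)$.
\end{lemma}

\begin{proof}
Start the pair from $(x_1+\ep y,v)$ and $(x_1,v_*)$. Consider the reference process in which the pair has no Poisson clocks, does not interact with the environment, and feels its mutual force only during $[0,b]$. Fix $(y,v,v_*)$ with $y\ne0$. The $O(\cdot)$ bounds below hold in probability with respect to the noise of the pair. Their constants depend on $(y,v,v_*)$ but not on $\omega$.

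\emph{The collision.} Put $y(\tau):=(x_0-x_1)(\ep\tau)/\ep$. Let $\bar y$ be the orbit of \eqref{eq:2body} with the same data, and let $e:=y-\bar y$. On $[0,b]$, the Brownian motions and the periodic images change the velocities by at most $\varpi=O(\sqrt b)$. As long as $|e(\tau)|\le\frac c2\jp\tau$, with $c$ as in \eqref{eq:escape}, the smoothed core is not reached and
\[
|\dot e(\tau)|\le2\varpi+C\int_0^\tau\jp{\tau'}^{-s-2}\,\tau'\sup_{[0,\tau']}|\dot e|\;d\tau'.
\]
Gr\"onwall's lemma and continuity give $\sup_{\tau\le b/\ep}|\dot e|=O(\sqrt b)$. The total momentum changes only through the noise, and $(\ep/b)^s\le\sqrt b$. Thus, at time $b$, both positions are $x_1+O(b)$, and the velocities are $v^++O(\sqrt b)$ and $v_*^++O(\sqrt b)$. The speeds are $O(1)$ on $[0,2h]$.

\emph{The omitted forces.} For $r\in[b,2h]$, the relative position is $r(u^++o(1))$. The omitted mutual force therefore has cost $O(\ep^{2s}b^{-2s-1})=o(1)$.

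Next, compare the pair with two straight probes with velocities $v^+$ and $v_*^+$. At time $b$, the positions differ by $O(b)$ and the velocities by $O(\sqrt b)$. A constant drift on an interval of length $b^{2/3}\ll h$ removes the difference in velocity. It has cost $O(b^{1/3})$ and lets the difference in position change by $O(b^{7/6})$. By Lemma \ref{lem:gir}, the pair can thus be coupled with the probes, independently of the environment, so that the positions differ by $O(b)$ on all of $[0,2h]$ with probability tending to one.

A shift of size $O(b)$ changes $\kappa_0$ by a bounded factor. By Lemma \ref{lem:probe}, (P1) and \eqref{eq:cost}, the forces between the pair and the environment have cost $\simeq0$. So, up to an error $\simeq0$, we may compute $\Phi^t$ from $\Phi^{t+2h}$ along the reference process.

\emph{The final law.} Given their states at time $b$, the pair and the probes have Gaussian laws at time $2h$ with the same covariance. The means differ by $O(b+h\sqrt b)$ in position and $O(\sqrt b)$ in velocity. The total variation distance is $O(bh^{-3/2}+\sqrt{b/h})=o(1)$. Dominated convergence in $(y,v,v_*)$ completes the proof.
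\end{proof}

\subsection{Removal of the recoil}
Corollary \ref{cor:dir} cannot be applied at the time of the collision, when $x_0$ is tied to $x_1$. We apply it at the later times $h$ and $2h$. Two changes of velocity are enough to erase the initial velocity of particle $1$ from both its final position and its final velocity.

\begin{lemma}\label{lem:recoil}
Let $\bar X(\omega,v):=\int X(\omega,v,a)M(a)\,da$. Then $X(\omega,v,a)\simeq\bar X(\omega,v)$.
\end{lemma}

\begin{proof}
Let particle $0$ be a straight probe with velocity $v$. Let particle $1$ be a broken probe with velocities $a,a'$, and reset its velocity to $a''$ at time $2h$. Together with the environment, they define a process $\zeta(r)=(z_0(r),Z(r))$. We claim that
\begin{multline}\label{eq:chain}
X(\omega,v,a)\simeq\E\,\Phi^{t+h}(\zeta(h^-))\simeq\E\,\Phi^{t+h}(\zeta(h^+))\\
\simeq\E\,\Phi^{t+2h}(\zeta(2h^-))\simeq\E\,\Phi^{t+2h}(\zeta(2h^+)),
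\end{multline}
where the expectations are over the noises.

\emph{The first and third relations.} These amount to switching on all forces during $[h,2h]$, respectively without and with the reset at time $h$. Lemma \ref{lem:probe} handles the forces involving the environment. Up to an error $o(h)$, the relative position of the two probes is $r(v-a)$ in the first case and $h(v-a)+(r-h)(v-a')$ in the second. Since $d\ge2$, for almost every value of the parameters its length is bounded below by a positive multiple of $h$. The mutual force thus has cost $O(\ep^{2s}h^{-2s-1})=o(1)$. These estimates also show that $\Xc(\zeta(r))\simeq1$ for $r=h,2h$.

\emph{The second and fourth relations.} For $r=h$ and $r=2h$, we first check that
\begin{equation}\label{eq:dom}
\operatorname{Law}\big(t+r,Z(r^-)\big)\preceq dt\,F^t.
\end{equation}
At time $0$, the law is a restriction of $dt\,M\bar F^t$, and \eqref{eq:contig} applies. By Lemma \ref{lem:probe}, the evolution of $Z$ between resets may be replaced by the true $n$-particle evolution. That evolution sends $F^t$ to $F^{t+h}$, which proves \eqref{eq:dom} for $r=h$. The reset sends $F^{t+h}$ to $M\bar F^{t+h}$. Applying \eqref{eq:contig} again and evolving once more proves \eqref{eq:dom} for $r=2h$.

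Condition on $\omega$ and on the path of $Z$ up to time $r^-$. The velocity $v_0(r)$ is centered Gaussian with variance $1+2\sigma r\le2$ in each coordinate. Given also $v$ and $v_0(r)$, the position $x_0(r)$ has density at most $Ch^{-3d/2}$. Hence $z_0(r)$ has conditional density at most $Ch^{-3d/2}e^{-|v_0|^2/4}$. The new velocity of particle $1$ is independent with law $M$. The conditional expectation of
\[
\Xc\,\big|\Phi^{t+r}(\zeta(r^+))-\Phi^{t+r}(\zeta(r^-))\big|^2
\]
is therefore at most $\min\{4,\,Ch^{-3d/2}D(t+r,Z(r^-))\}$.

By Corollary \ref{cor:dir} and $Nh^{3d/2}\to\infty$, the function $h^{-3d/2}D$ tends to zero in measure for $dt\,F^t$. By \eqref{eq:dom}, it does so under the law of $(t+r,Z(r^-))$ as well. This proves \eqref{eq:chain}.

\emph{Conclusion.} In $\zeta(2h^+)$, particle $1$ has velocity $a''$. Its position is $x_1+h(a+a')$ plus a noise term that does not depend on the parameters. The last member of \eqref{eq:chain} thus has the form $Y(\omega,v,a+a',a'')$. By (P1), we may replace $a'$ by $a'-a$, which gives $X(\omega,v,a)\simeq Y(\omega,v,a',a'')$. The right-hand side does not involve $a$, and all these functions are bounded. Averaging over $a$ gives $\bar X\simeq Y$, and the lemma follows.
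\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Lemma \ref{lem:binary}, Lemma \ref{lem:recoil} and (P1) give \eqref{eq:K1}. The relation \eqref{eq:PsiX} and Lemma \ref{lem:recoil} give \eqref{eq:K2}.
\end{proof}

\section{Application: the Boltzmann--Grad limit}\label{sec:app}

We deduce Theorem \ref{thm:main} from a stronger statement: one particle is almost independent of all the others taken together. Set
\[
\delta_n(t):=\|F_n^t-f^t\otimes F^t_{n-1}\|_{L^1},\qquad \delta(t):=\sup_{m\in\Z}\ \limsup_{N\to\infty}\ \sup_{t'\le t}\delta_{N-m}(t').
\]

\begin{thm}\label{thm:strong}
Under the assumptions of Theorem \ref{thm:main}, $\delta(T)\le C\sigma\exp(C|\log\sigma|^{1-\nu})$.
\end{thm}

\subsection{Identification of the collision operator}
Let $\mu_Z:=\frac1n\sum_{j=1}^n\delta_{z_j}$ be the empirical measure. With $q^t$ from Lemma \ref{lem:q}, put
\[
\varphi^t_Z(x,v_*):=\int\Psi^t\big((x,v),Z\big)\,q^t(x,v,v_*)\,dv.
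\]

\begin{lemma}\label{lem:ident}
We have
\[
\big|\langle\Phi^{t_*},f^{t_*}\otimes F^{t_*}-F_{n+1}^{t_*}\rangle\big|\le C\sigma+\int_0^{(t_*-2h)_+}\E_{Z\sim F^t}\Big|\int\varphi_Z^t\,d(f^t-\mu_Z)\Big|\,dt+o(1).
\]
\end{lemma}

\begin{proof}
The quantity $\langle\Phi^t,F^t_{n+1}\rangle$ is constant in time. Apply \eqref{eq:dual} with $p=f$, and use \eqref{eq:B}, \eqref{eq:time0}, \eqref{eq:cut} and $\|\mathcal A^*f\|_{L^1}\le C$. Up to an error $C\sigma+o(1)$, the pairing in the statement equals
\begin{equation}\label{eq:two}
\int\langle\Phi^t,\Cc[f]\rangle\,dt+\int\langle\Phi^t,Q(f^t,f^t)\otimes F^t\rangle\,dt.
\end{equation}
By Proposition \ref{prop:comm} and Lemma \ref{lem:apriori}(2), a time interval of length $2h$ contributes $O(\sqrt{h/\sigma})$. We may therefore integrate over $0\le t\le t_*-2h$ only.

\emph{The first term.} Fix $R\ge2$. Replacing $\Cc$ by $\Cc_R$ costs at most $C_\sigma R^{d-1-s}$, by Proposition \ref{prop:comm}. Let $\Tc_R$ be the operator $\Tc$ with the force of $\g-\g_R$. By symmetry and the substitution $x_0=x_1+\ep y$, for small $\ep$,
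\begin{multline*}
\int\langle\Phi^t,\Cc_R[f]\rangle\,dt=n\ep^{d-1}\int d\mf\int_{\R^{3d}}\Phi^t\big((x_1+\ep y,v),(x_1,v_*),Z'\big)\Big(\prod_{k\ge2}\chi_k\Big)\\
\times\Tc_R(\chi p\psi)\Big|_{p=f^t(x_1+\ep y,\cdot)}\,dy\,dv\,dv_*.
\end{multline*}
The last factor is supported in $|y|\le R$ and is bounded by
\[
C_Re^{-|v|^2/(2A)}\big(\jp{v_*}+|\nabla\log\psi|\big)\psi.
\]
By Lemma \ref{lem:apriori}, $\jp{v_*}+|\nabla\log\psi|$ is bounded in $L^2(dt\,F^t)$, uniformly in $N$. By Cauchy--Schwarz and (P2), any bounded factor that is $\simeq0$ contributes $o(1)$.

We may thus replace $\prod_{k\ge2}\chi_k$ by $1$, using Lemma \ref{lem:apriori}(3), and $\Phi^t$ by $\bar X(\omega,v^+)$, using \eqref{eq:K1}. By \eqref{eq:reg}, we may also replace $p$ by $f^t(x_1,\cdot)$. Finally, we restore $\Tc$ in place of $\Tc_R$, which costs $C_\sigma R^{d-1-s}$ by Lemma \ref{lem:trunc}. Let $N\to\infty$ and then $R\to\infty$. Lemmas \ref{lem:scat} and \ref{lem:q} give
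\[
\int\langle\Phi^t,\Cc[f]\rangle\,dt=-\int dt\;\E_{Z\sim F^t}\int\bar X(\omega,v)\,q^t(x_1,v,v_1)\,dv+o(1).
\]

We now replace $\bar X(\omega,v)$ by $\Psi^t((x_1,v),Z)$. The region $|v_1|>L$ contributes $O(L^{-2\nu})$, by the energy bound. For $|v_1|\le L$, the functions $q^t(x_1,\cdot,v_1)$ form a compact, hence uniformly integrable, subset of $L^1$. So \eqref{eq:K2} and (P2) justify the replacement. By symmetry in the labels, the first term of \eqref{eq:two} equals
\[
-\int dt\,\E\int\varphi^t_Z\,d\mu_Z+o(1).
\]

\emph{The second term.} Let $p\in C_c^\infty$ be independent of time. By \eqref{eq:dual}, \eqref{eq:cut} and Proposition \ref{prop:comm},
\[
\langle\Phi^t,p\otimes F^t\rangle=\langle\Phi^{t+2h},p\otimes F^{t+2h}\rangle+o(1),
\]
uniformly in $t$. The right-hand side equals $\langle\Psi^t,p\otimes F^t\rangle+o(1)$, because free evolution for a time $2h$ changes $p$ by $o(1)$ in $L^1$. By density, this holds uniformly for $p$ in compact subsets of $L^1$. The set $\{Q(f^t,f^t):t\le T\}$ is compact by Lemma \ref{lem:q}. Hence the second term of \eqref{eq:two} equals $\int dt\,\E\int\varphi_Z^tf^t+o(1)$.
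\end{proof}

\subsection{Closing the estimate}

\begin{lemma}\label{lem:lln}
For every $t$ and every $\Theta\ge1$,
\[
\limsup_{N\to\infty}\ \indic_{t\le t_*-2h}\,\E\Big|\int\varphi_Z^t\,d(f^t-\mu_Z)\Big|\le C\big(\Theta^{1-\nu}\delta(t)+\sigma+e^{-\Theta/(2A)}\big).
\]
\end{lemma}

\begin{proof}
We omit $t$ from the notation. Taking marginals in the definition of $\delta_n$ gives, for $j\le n$,
\[
\|F_{n;j}-F_{n-1;j-1}\otimes f\|_{L^1}\le\delta_n,\qquad \|F_{n;j-1}-F_{n-1;j-1}\|_{L^1}\le\delta_n.
\]
Hence $\|F_{n;j}-F_{n;j-1}\otimes f\|_{L^1}\le2\delta_n$. Successively couple the conditional law of $z_j$ given $z_1,\dots,z_{j-1}$ maximally with $f$. This produces independent variables $\bar z_1,\dots,\bar z_n$ with law $f$ such that the events $E_j:=\{z_j\ne\bar z_j\}$ satisfy $\Pb(E_j)\le\delta_n$.

By \eqref{eq:reg},
\[
\E\jp{\bar v_j}^2\indic_{E_j}\le\Theta\delta_n+Ce^{-\Theta/(2A)}.
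\]
By Lemma \ref{lem:apriori}(1),
\[
\E\jp{v_j}^2\indic_{E_j}-\E\jp{\bar v_j}^2\indic_{E_j}=\E|v_j|^2-\E|\bar v_j|^2\le C\sigma+o(1).
\]
Since $|\varphi_Z(x,v_*)|\le C\jp{v_*}^{2-2\nu}\le C(\Theta^{1-\nu}+\Theta^{-\nu}\jp{v_*}^2)$, we conclude that
\[
\E\Big|\int\varphi_Z\,d(\mu_{\bar Z}-\mu_Z)\Big|\le C\big(\Theta^{1-\nu}\delta_n+\sigma+e^{-\Theta/(2A)}\big)+o(1).
\]

It remains to show that $\E|\int\varphi_Z\,d(f-\mu_{\bar Z})|\to0$. Here $\varphi_Z$ depends on the sample, so we use a uniform bound. The region $|v_*|>L$ contributes $O(L^{-2\nu})$. Partition the rest into cells of side $w$ in $x$ and side $\alpha$ in $v_*$, where $N^{-1/d}\ll w\ll h^{3/2}$. By \eqref{eq:Lip} and the continuity of $q$, the oscillation of $\varphi_Z$ on a cell tends to zero as $N\to\infty$ and then $\alpha\to0$, uniformly in $Z$. There are $o(n)$ cells $B$, so Cauchy--Schwarz gives $\E\sum_B|\mu_{\bar Z}(B)-f(B)|\to0$. Finally let $L\to\infty$.
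\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Fix $t$ and $m$. The difference $f\otimes F_n-F_{n+1}$ is symmetric in $z_1,\dots,z_n$. We can therefore choose $t_*\le t$ and $\Phi^{t_*}$ so that the pairing in Lemma \ref{lem:ident} is within $o(1)$ of $\sup_{t'\le t}\delta_{n+1}(t')$. The integrand in that lemma is bounded, by the energy estimate. Lemma \ref{lem:lln} and the reverse Fatou lemma give, after taking the supremum over $m$,
\[
\delta(t)\le C\big(\sigma+e^{-\Theta/(2A)}\big)+C\Theta^{1-\nu}\int_0^t\delta(t')\,dt'.
\]
The function $\delta$ is nondecreasing and bounded by $2$, and $C$ does not depend on $\sigma$. Apply Gr\"onwall's lemma with $\Theta=1+2A|\log\sigma|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking marginals and telescoping gives
\[
\|F^t_{N;k}-(f^t)^{\otimes k}\|_{L^1}\le\sum_{m=0}^{k-1}\delta_{N-m}(t).
\]
Now apply Theorem \ref{thm:strong}.
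\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:van}]
For each $j\ge1$, Theorem \ref{thm:main} provides $\sigma^{(j)}\le1/j$ and $N_j>N_{j-1}$ such that the error on $[0,T]$ is at most $1/j$ for all $k\le j$ and $N\ge N_j$. Set $\sigma_N=\sigma^{(j)}$ for $N_j\le N<N_{j+1}$. For a global solution, use the interval $[0,j]$ at step $j$.
\end{proof}

\end{document}
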